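\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Co}[Th]{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\bbR}{\mathbb R}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Aldous' theorem for exchangeable pair dynamics]{Aldous' spectral gap theorem for all exchangeable pair dynamics: the complete graph is extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an exchangeable probability measure and the heat-bath dynamics that resamples pairs of coordinates along the edges of a weighted graph, while conserving some quantity. We prove that the ratio of its spectral gap to that of the random walk is smallest on the complete graph. No assumption is made on the single-site space, on the form of the measure, or on the weights. Thus Aldous' identity holds on every graph as soon as it holds in mean field, and for product measures it holds on every graph if and only if it holds on the triangle. For uniform permutations this is the theorem of Caputo, Liggett and Richthammer, which is an input to the proof. The new ingredients are a reduction of the general problem to two exclusion particles, and a sharp inequality for a shifted effective resistance.
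\end{abstract}

\maketitle

\section{Introduction}

\noindent
Many conservative Markov processes evolve by redistributing the contents of two sites at a time. When all pairs interact at the same rate, symmetry often allows one to compute the spectral gap. This paper shows that such a computation gives a sharp bound for every other geometry. We first describe the class of processes.

\subsection{Pair systems}
Let $V=\{1,\dots,n\}$, $n\ge2$, and let $E$ be the set of pairs $xy=\{x,y\}\subset V$. Let $\sigma\mapsto U_\sigma$ be an orthogonal representation of the symmetric group $S_n$ on a real Hilbert space $\cH$. Complex spaces are included by taking the real part of the inner product. Write $U_{xy}$ for the operator that represents the transposition of $x$ and $y$.

A \emph{pair system} is a family $(T_{xy})_{xy\in E}$ of self-adjoint operators on $\cH$ such that
\begin{equation}\label{axioms}
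0\le T_{xy}\le 1,\qquad U_{xy}T_{xy}=T_{xy},\qquad
U_\sigma T_{xy}U_\sigma^{-1}=T_{\sigma(x)\sigma(y)} .
\end{equation}

The main example is the \emph{heat bath}. Let $\nu$ be an exchangeable probability measure on $X^V$, where $X$ is any measurable space. Put $\cH=L^2(\nu)$ and $U_\sigma f(\omega)=f(\omega\circ\sigma)$. Fix a symmetric measurable function $q$ on $X^2$, which describes what an update preserves. Let $\cF_{xy}$ be the $\sigma$-field generated by $q(\omega_x,\omega_y)$ and by the coordinates $\omega_z$, $z\ne x,y$. Then
$$
T_{xy}f=\nu[f\mid\cF_{xy}]
$$
defines a pair system. Kac's walk, the Kipnis--Marchioro--Presutti (KMP) model and the binary collision processes of \cite{C} are of this form. We do not require $\nu$ to be a product measure, or a conditioned one.

\subsection{Random walk and pair dynamics on a weighted graph}
A weighted graph $G$ is given by numbers $c_{xy}\ge0$, $xy\in E$. We always suppose that the edges of positive weight connect $V$. The Laplacian of $G$ is
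$$
Lu(x)=\sum_{y\ne x}c_{xy}(u(x)-u(y)),
$$
and its smallest positive eigenvalue $\lambda(G)$ is the spectral gap of the random walk. The complete graph with unit weights is denoted by $K_n$, so that $\lambda(K_n)=n$.

For a pair system we set
\begin{equation}\label{defH}
H_G=2\sum_{xy\in E}c_{xy}(1-T_{xy}).
\end{equation}
In the heat-bath case, $-H_G$ generates the process that resamples the pair $xy$ at rate $2c_{xy}$. If $\nu$ is uniform on permutations, then $T_{xy}=(1+U_{xy})/2$, and this is the interchange process with rates $c_{xy}$.

A vector $v$ is \emph{symmetric} if $U_\sigma v=v$ for all $\sigma$. If $H_Gv=0$, then $T_{xy}v=v$, and hence $U_{xy}v=v$, on every edge of positive weight. Thus $v$ is symmetric, and by \eqref{axioms} it is fixed by all the $T_{xy}$. The kernel $\cN$ of $H_G$ is therefore independent of $G$ and consists of symmetric vectors. We define
$$
\gap(G)=\inf\{\ip v{H_Gv}:\ v\perp\cN,\ \|v\|=1\}.
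$$

We call the system \emph{conservative} if there are vectors $a_x\in\cH$, $x\in V$, with $a_1\ne a_2$ and $U_\sigma a_x=a_{\sigma(x)}$, such that $T_{xy}$ fixes $a_x+a_y$ and all $a_z$ with $z\ne x,y$. One should think of $a_x$ as the mass or the energy at $x$. In this case $2(1-T_{xy})a_x=a_x-a_y$, so that
$$
H_G\sum_xu(x)a_x=\sum_xLu(x)\,a_x .
$$
For $u$ of mean zero, $\|\sum_xu(x)a_x\|^2=\frac12\|a_1-a_2\|^2\sum_xu(x)^2$. Consequently every conservative system satisfies
\begin{equation}\label{upper}
\gap(G)\le\lambda(G).
\end{equation}
Equality in \eqref{upper} is what we call \emph{Aldous' identity}.

\subsection{Main result}
The ratio of the two sides of \eqref{upper} is always smallest in mean field.

\begin{Th}\label{main}
For every pair system and every weighted graph $G$ on $n$ vertices,
\begin{equation}\label{th}
\frac{\gap(G)}{\lambda(G)}\ \ge\ \min\Big\{1,\ \frac{\gap(K_n)}{n}\Big\}.
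\end{equation}
In particular, every conservative system satisfies
$$
\min_G\ \frac{\gap(G)}{\lambda(G)}=\frac{\gap(K_n)}{\lambda(K_n)},
$$
and Aldous' identity holds for all $G$ if and only if it holds for $K_n$.
\end{Th}

For product systems the mean-field problem can in turn be reduced to three sites. Let $W$ be a Hilbert space, and let $T$ be an orthogonal projection on $W\otimes W$ whose range consists of symmetric tensors. Letting $T$ act on the factors $x,y$ of $W^{\otimes n}$ gives a pair system for each $n$. We call this a \emph{local model}. The model is called conservative if the range of $T$ contains $o\otimes o$ and $o\otimes a+a\otimes o$ for some orthonormal $o,a\in W$. Its pair systems are then conservative, with $a_x$ equal to $a$ in the factor $x$ and to $o$ in the others. The heat bath for a product measure $\mu^{\otimes n}$ is a local model with $W=L^2(\mu)$ and $o=1$.

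\begin{Co}\label{triangle}
Given a local model, put $\gamma_3=\min\{1,\gap(K_3)/3\}$. For every $n\ge3$ and every weighted graph $G$ on $n$ vertices,
\begin{equation}\label{tri}
\gap(G)\ \ge\ \Big[(3\gamma_3-2)\Big(1-\frac2n\Big)+\frac2n\Big]\lambda(G).
\end{equation}
A conservative local model satisfies Aldous' identity on all finite weighted graphs if and only if it does so on the unweighted triangle.
\end{Co}

For the interchange process, Diaconis and Shahshahani \cite{DS} found that $\gap(K_n)=n$. In that case \eqref{th} is Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. Their result has since been followed by identities for other models, among them binomial splitting \cite{QS} and, in a range of parameters, the inclusion process \cite{KS}. The identity fails for Kac's walk and for the KMP model. For the KMP model, Caputo, Quattropani and Sau \cite{CQS} proved that polynomials of degree two attain the gap. They also obtained a sharp comparison with the random walk, which for identical sites and pair updates is the corresponding case of \eqref{th}. These extensions rely on dualities or other structure particular to the model.

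Comparisons with mean field have a history of their own. Sasada \cite{S} transferred mean-field gaps of binary collision processes to lattice boxes, with a loss in the constant. Alon and Kozma \cite{AK} compared the interchange process on a graph with that on $K_n$, at the cost of the mixing time of the walk. The closest analogue of Theorem \ref{main} that we know is due to Hermon and Salez \cite{HS}. It gives the constant one for zero range processes, by a comparison of Dirichlet forms.

The corresponding comparison $H_G\ge\frac{\lambda(G)}nH_{K_n}$ is false for pair systems. To see this, take $T_{xy}=(1+U_{xy})/2$ on the two-dimensional irreducible representation of $S_4$. Then $\gap(K_4)=6$, while the unweighted $4$-cycle has $\gap=\lambda=2$. The same example shows that the minimum with $1$ in \eqref{th} cannot be removed.

Our proof uses the theorem of \cite{CLR}, and so does not give a new proof of it. That theorem controls the vectors orthogonal to the symmetric ones, while the mean-field gap controls the symmetric ones. The difficulty is that $H_G$ couples the two subspaces: adding a nonsymmetric correction to a symmetric vector may lower its energy. In Section \ref{reduction} we bound this effect by a problem for two exclusion particles, in which the model enters only through three numbers. Section \ref{resistance} solves that problem with no loss, using the effective resistance of $G$ at a shifted energy. Corollary \ref{triangle} and some examples are treated in Section \ref{examples}.

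All updates in this paper involve two sites. Caputo's conjecture on shuffles of larger blocks, for which see \cite{AKP}, is not settled here.

\section{Reduction to two particles}\label{reduction}

\noindent
When $n=2$ every graph is a multiple of $K_2$, and there is nothing to prove. We assume from now on that $n\ge3$.

\subsection{Separating the transpositions}
On any orthogonal representation of $S_n$ define
$$
\Gamma=\sum_{e\in E}c_e(1-U_e).
$$
Every vector has an orthogonal decomposition $v=v_0+v'$, where $v_0=\frac1{n!}\sum_\sigma U_\sigma v$ is symmetric. The operator $\Gamma$ annihilates symmetric vectors and preserves their orthogonal complement.

\begin{Th}[{\cite[Theorem 1.1]{CLR}}]\label{clr}
If $v'$ is orthogonal to all symmetric vectors, then $\ip{v'}{\Gamma v'}\ge\lambda(G)\|v'\|^2$.
\end{Th}

The result is stated in \cite{CLR} for real functions on $S_n$. To obtain the form above, apply it to the coordinates of the function $\sigma\mapsto U_\sigma v'$. This function has mean zero, variance $\|v'\|^2$ and Dirichlet form $\ip{v'}{\Gamma v'}$.

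By \eqref{axioms}, $T_e$ vanishes on the $(-1)$-eigenspace of $U_e$ and preserves its $(+1)$-eigenspace. Hence the operators $\Pi_e=\frac12(1+U_e)-T_e$ satisfy
\begin{equation}\label{split}
0\le\Pi_e\le1,\qquad U_\sigma\Pi_eU_\sigma^{-1}=\Pi_{\sigma e},\qquad
H_G=\Gamma+2\sum_{e\in E}c_e\Pi_e .
\end{equation}

\subsection{Functions of pairs}
Equip $\bbR^E$ with the inner product $\ip gh=\sum_eg_eh_e$ and with the natural action of $S_n$. On this space $-\Gamma$ is the generator of the two-particle exclusion process:
\begin{equation}\label{excl}
(\Gamma g)_{xy}=\sum_{z\ne x,y}\big[c_{xz}(g_{xy}-g_{zy})+c_{yz}(g_{xy}-g_{xz})\big].
\end{equation}
There is an orthogonal decomposition $\bbR^E=\cP_0\oplus\cP_1\oplus\cP_2$, where
\begin{itemize}
\item $\cP_0$ consists of the constants;
\item $\cP_1$ consists of the functions $xy\mapsto u(x)+u(y)$ with $\sum_xu(x)=0$;
\item $\cP_2$ consists of the functions with $\sum_{y\ne x}g_{xy}=0$ for every $x$.
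\end{itemize}
The dimensions are $1$, $n-1$ and $n(n-3)/2$. By Young's rule these are the inequivalent irreducible representations $(n)$, $(n-1,1)$ and $(n-2,2)$, except that $\cP_2=0$ when $n=3$. We write $g=g_0+g_1+g_2$ accordingly.

Fix a symmetric unit vector $v_0\in\cH$. By \eqref{split}, the number $p=\ip{v_0}{\Pi_ev_0}$ does not depend on $e$, and
\begin{equation}\label{defR}
R:=\frac1n\ip{v_0}{H_{K_n}v_0}=(n-1)p .
\end{equation}
The link between $\cH$ and the two-particle space is the map
$$
A:\bbR^E\to\cH,\qquad Ag=\sum_{e\in E}g_e\,\Pi_ev_0 .
$$
It commutes with $S_n$, and hence with $\Gamma$. In particular $A\cP_0$ consists of symmetric vectors, while $A\cP_1$ and $A\cP_2$ are orthogonal to all symmetric vectors.

\begin{Le}\label{trace}
The operator $A^*A$ acts on $\cP_j$ as a scalar $N_j\ge0$. Moreover,
$$
N_1\le\frac{np}2,\qquad\text{and}\qquad
N_2\le p\Big(1+\frac{2-R}{n-3}\Big)\quad\text{if }n\ge4 .
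$$
\end{Le}

\begin{proof}
The first assertion is Schur's lemma. Since $\Pi_e^2\le\Pi_e$,
$$
\tr A^*A=\sum_e\|\Pi_ev_0\|^2\le|E|\,p .
$$
For the constant function $1$ we have $N_0|E|=\|A1\|^2\ge\ip{v_0}{A1}^2=|E|^2p^2$. Subtracting $N_0$ from the trace gives
$$
(n-1)N_1+\frac{n(n-3)}2N_2\le\frac{n(n-1)}2\,p(1-p).
$$
Both bounds follow, because $(n-1)(1-p)=(n-3)+(2-R)$.
\end{proof}

\subsection{The resistance inequality}
The next statement concerns the graph alone. Its proof is given in Section \ref{resistance}.

\begin{Th}\label{res}
Suppose that $\lambda(G)=1$ and $0\le\theta\le1$. There is a function $r\in\bbR^E$ with the following properties. If $b_e=c_er_e$ and $B=\sum_eb_e$, then $B>0$,
\begin{equation}\label{poisson}
b_1=-\frac1n(\Gamma-\theta)r_1,\qquad b_2=-\frac12(\Gamma-\theta)r_2,
\end{equation}
and
\begin{equation}\label{resineq}
\ip{b_0}{r_0}-\frac{2-\theta}{n-3}\,\ip{b_2}{r_2}\ \le\ \frac{2B^2}{n-1}.
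\end{equation}
When $n=3$, the term containing $b_2$ is omitted.
\end{Th}

\subsection{Proof of Theorem \ref{main}}
We prove a more precise estimate, in which the mean-field gap is replaced by the mean-field energy of one vector.

\begin{Pro}\label{strong}
Let $v=v_0+v'$ with $\|v_0\|=1$, and let $R$ be given by \eqref{defR}. Then
$$
\ip v{H_Gv}\ \ge\ \lambda(G)\big(R+\min\{1,R\}\,\|v'\|^2\big).
$$
\end{Pro}

\begin{proof}
Rescale the weights so that $\lambda(G)=1$. Put $\theta=\min\{1,R\}$, and take $r,b,B$ from Theorem \ref{res}. By Theorem \ref{clr}, the operator $\Gamma-\theta$ is nonnegative on the orthogonal complement of the symmetric vectors, both in $\cH$ and in $\bbR^E$. Together with \eqref{poisson}, this gives
$$
\varepsilon_j:=-\ip{b_j}{r_j}\ge0,\qquad j=1,2 .
$$
Let $s$ be a real number, to be chosen later. We shall complete two squares.

First, $\Pi_e$ is nonnegative on the vector $v-\frac12sr_ev_0$. Multiplying this inequality by $2c_e$ and summing over $e$, we find
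\begin{equation}\label{sq1}
2\sum_ec_e\ip v{\Pi_ev}\ \ge\ 2s\ip v{Ab}-\frac{s^2p}2\ip br .
\end{equation}
Set $w=A(\frac1nr_1+\frac12r_2)$. This vector is orthogonal to all symmetric vectors, and \eqref{poisson} gives $A(b_1+b_2)=-(\Gamma-\theta)w$. Since $\ip{v_0}{Ab}=pB$ and $\ip{v'}{Ab_0}=0$, we have
\begin{equation}\label{linear}
\ip v{Ab}=pB-\ip{v'}{(\Gamma-\theta)w}.
\end{equation}

Second, $\Gamma-\theta$ is nonnegative on the vector $v'-sw$. Also,
$$
\ip w{(\Gamma-\theta)w}=-\ip w{A(b_1+b_2)}=\frac{N_1\varepsilon_1}n+\frac{N_2\varepsilon_2}2 .
$$
It follows that
\begin{equation}\label{sq2}
\ip{v'}{(\Gamma-\theta)v'}-2s\ip{v'}{(\Gamma-\theta)w}
\ \ge\ -s^2\Big(\frac{N_1\varepsilon_1}n+\frac{N_2\varepsilon_2}2\Big).
\end{equation}

Now combine \eqref{split} with \eqref{sq1}--\eqref{sq2}. Using $\ip v{\Gamma v}=\ip{v'}{\Gamma v'}$ and $\ip br=\ip{b_0}{r_0}-\varepsilon_1-\varepsilon_2$, we obtain
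\begin{equation}\label{both}
\ip v{H_Gv}-\theta\|v'\|^2\ \ge\ 2spB-s^2D,
\end{equation}
where
$$
D=\frac p2\ip{b_0}{r_0}+\Big(\frac{N_1}n-\frac p2\Big)\varepsilon_1+\frac{N_2-p}2\,\varepsilon_2 .
$$
The last term is absent when $n=3$. By Lemma \ref{trace}, the middle term is nonpositive. The same lemma, the inequality $R\ge\theta$ and \eqref{resineq} give
$$
D\le\frac p2\Big(\ip{b_0}{r_0}+\frac{2-\theta}{n-3}\,\varepsilon_2\Big)\le\frac{pB^2}{n-1}.
$$
With $s=(n-1)/B$, the right side of \eqref{both} is therefore at least $(n-1)p=R$.
\end{proof}

To deduce Theorem \ref{main}, let $\gamma=\min\{1,\gap(K_n)/n\}$ and take $v\perp\cN$. If $v_0=0$, then $H_G\ge\Gamma$ and Theorem \ref{clr} give $\ip v{H_Gv}\ge\lambda(G)\|v\|^2$. Otherwise, normalize $v$ so that $\|v_0\|=1$. Since $\cN$ consists of symmetric vectors, we have $v_0\perp\cN$, and so $R\ge\gamma$. Proposition \ref{strong} now yields $\ip v{H_Gv}\ge\gamma\lambda(G)\|v\|^2$. This proves \eqref{th}. The assertions about conservative systems follow from \eqref{th} and \eqref{upper}. \qed

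\section{Proof of the resistance inequality}\label{resistance}

\noindent
Throughout this section $\lambda(G)=1$ and $0\le\theta\le1$. Let $P$ be the orthogonal projection of $\bbR^V$ onto the functions of mean zero, so that $P_{xy}=\delta_{xy}-1/n$.

For a symmetric matrix $Y$ with zero row sums, define $r^Y\in\bbR^E$ by
$$
r^Y_{xy}=Y_{xx}+Y_{yy}-2Y_{xy}.
$$
We have $\sum_{y\ne x}r^Y_{xy}=nY_{xx}+\tr Y$. These row sums determine the first two components of $r^Y$, and the third is found by subtraction:
\begin{equation}\label{components}
\begin{aligned}
(r^Y_0)_{xy}&=\frac{2\tr Y}{n-1},\\
(r^Y_1)_{xy}&=\frac n{n-2}\Big(Y_{xx}+Y_{yy}-\frac{2\tr Y}n\Big),\\
(r^Y_2)_{xy}&=-2Y_{xy}-\frac{2(Y_{xx}+Y_{yy})}{n-2}+\frac{2\tr Y}{(n-1)(n-2)}.
\end{aligned}
\end{equation}

Let $\Phi$ be the inverse of $L-\theta/2$ on the functions of mean zero, extended by zero on the constants. Since $\lambda(G)=1$,
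\begin{equation}\label{phi}
L\Phi=P+\frac\theta2\Phi,\qquad 0\le\Phi\le\frac2{2-\theta}P .
\end{equation}
We take $r=r^\Phi$. For $\theta=0$, the number $r_{xy}$ is the effective resistance between $x$ and $y$. The shift by $\theta/2$ reflects the fact that two particles share the energy $\theta$.

Since $\Phi\ge0$, we have $b_e=c_er_e\ge0$. Writing $\varphi=\tr\Phi/(n-1)$, we also have
\begin{equation}\label{Bphi}
B=\tr(L\Phi)=(n-1)\Big(1+\frac{\theta\varphi}2\Big)>0,\qquad \ip{b_0}{r_0}=2\varphi B .
\end{equation}

\subsection{A Poisson equation for two particles}

\begin{Le}\label{lepoisson}
The functions $r$ and $b$ satisfy \eqref{poisson}.
\end{Le}

\begin{proof}
Put $d(x)=\Phi_{xx}$ and $r_{yy}=0$. Fix $x\ne y$, and apply $L$ at the point $x$ to the function $z\mapsto r_{zy}=d(z)+d(y)-2\Phi_{zy}$. By \eqref{phi},
$$
\sum_{z\ne x,y}c_{xz}(r_{xy}-r_{zy})+c_{xy}r_{xy}=Ld(x)+\frac2n-\theta\Phi_{xy}.
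$$
Add the same identity with $x$ and $y$ exchanged. Using \eqref{excl} and $-2\Phi_{xy}=r_{xy}-d(x)-d(y)$, we get
\begin{equation}\label{identity}
2b_{xy}+((\Gamma-\theta)r)_{xy}=(L-\theta)d(x)+(L-\theta)d(y)+\frac4n .
\end{equation}
The right side has no component in $\cP_2$, and $\Gamma$ preserves each $\cP_j$. This proves the second identity in \eqref{poisson}.

By \eqref{excl}, $\Gamma$ maps $xy\mapsto u(x)+u(y)$ to $xy\mapsto Lu(x)+Lu(y)$. In view of \eqref{components}, the $\cP_1$-component of the right side of \eqref{identity} is thus $\frac{n-2}n(\Gamma-\theta)r_1$. Hence $2b_1=-\frac2n(\Gamma-\theta)r_1$.
\end{proof}

\subsection{A pointwise bound}

\begin{Le}\label{pointwise}
Let $n\ge4$, and let $Y$ be positive semidefinite with zero row sums. Then
$$
(r^Y_2)_{xy}\le\frac{n-3}{n-1}\tr Y\qquad\text{for all }xy\in E.
$$
\end{Le}

\begin{proof}
We have $-2Y_{xy}\le Y_{xx}+Y_{yy}\le\tr Y$. By \eqref{components},
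\begin{align*}
(r^Y_2)_{xy}&\le\frac{n-4}{n-2}(Y_{xx}+Y_{yy})+\frac{2\tr Y}{(n-1)(n-2)}\\
&\le\frac{(n-1)(n-4)+2}{(n-1)(n-2)}\tr Y .
\end{align*}
The last numerator equals $(n-2)(n-3)$.
\end{proof}

\subsection{Proof of Theorem \ref{res}}
It remains to prove \eqref{resineq}. By \eqref{phi}, the matrix $Y=\frac2{2-\theta}P-\Phi$ is positive semidefinite, and
$$
\frac{\tr Y}{n-1}=\frac2{2-\theta}-\varphi\ \ge\ 0 .
$$
Since $r^P$ is constant, $r^Y_2=-r_2$. For $n\ge4$, Lemma \ref{pointwise} and the nonnegativity of $b$ give
$$
-\ip{b_2}{r_2}=\sum_eb_e(r_2^Y)_e\le(n-3)B\Big(\frac2{2-\theta}-\varphi\Big).
$$
By \eqref{Bphi}, the left side of \eqref{resineq} is therefore at most
$$
2\varphi B+B\big(2-(2-\theta)\varphi\big)=B(2+\theta\varphi)=\frac{2B^2}{n-1}.
$$
The same bound holds for $n=3$, because $2-(2-\theta)\varphi\ge0$. \qed

\section{Consequences for Markov chains on weighted graphs}\label{examples}

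\subsection{The triangle criterion}
We prove Corollary \ref{triangle}. The passage from $K_3$ to $K_n$ is due to Caputo \cite{C}; we recall his argument.

In a local model, the operators $Q_e=1-T_e$ are orthogonal projections, and those belonging to disjoint pairs commute. Let $S=\sum_eQ_e$. For a three-element set $\Delta\subset V$, let $S_\Delta=\sum_{e\subset\Delta}Q_e$. Since $2S_\Delta$ is $H_{K_3}$ tensored with an identity, $S_\Delta^2\ge\frac32\gamma_3S_\Delta$.

Each pair lies in $n-2$ triples, and two distinct pairs with a common vertex lie in exactly one. Moreover $Q_eQ_{e'}\ge0$ when $e$ and $e'$ are disjoint. Hence
$$
S^2\ \ge\ \sum_\Delta S_\Delta^2-(n-3)S\ \ge\ \Big[\frac32\gamma_3(n-2)-(n-3)\Big]S .
$$
As $H_{K_n}=2S$, this shows that
$$
\frac{\gap(K_n)}n\ge(3\gamma_3-2)\Big(1-\frac2n\Big)+\frac2n .
$$
The right side is at most $1$, so Theorem \ref{main} gives \eqref{tri}.

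If the model is conservative and $\gap(K_3)=3$, then \eqref{tri} and \eqref{upper} give Aldous' identity for all $n\ge3$. For $n=2$ the identity is immediate, since $H_G$ is then $\lambda(G)$ times a nonzero projection. The converse implication is trivial. \qed

\subsection{Aldous' identity on an interval of parameters}
Let each site hold $0$, $1$ or $2$ particles, with positive probabilities $\mu_0,\mu_1,\mu_2$. An update resamples a pair of sites given its total number of particles. The dynamics depends only on
$$
\rho=\frac{\mu_0\mu_2}{\mu_1^2},
$$
since a pair with total $2$ becomes $(1,1)$ with probability $\pi=1/(1+2\rho)$. Here $\gap(G)$ is the smallest of the gaps at fixed particle number.

\begin{Pro}
For every weighted graph $G$,
$$
\min\{1,\ 2\pi,\ 4(1-\pi)\}\,\lambda(G)\ \le\ \gap(G)\ \le\ \lambda(G).
$$
Aldous' identity holds for all $G$ if and only if $\frac16\le\rho\le\frac12$.
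\end{Pro}

\begin{proof}
The operator $H_{K_3}$ commutes with $S_3$. By Theorem \ref{clr}, it is at least $3$ on the orthogonal complement of the symmetric functions. Symmetric functions depend only on the multiset of occupation numbers. For the totals $0,1,5,6$ there is one multiset, and for the totals $2,3,4$ there are two.

With total $2$, the transitions $\{1,1,0\}\to\{2,0,0\}$ and back have rates $2(1-\pi)$ and $4\pi$. The total $4$ gives the same rates. With total $3$, the transitions $\{1,1,1\}\to\{2,1,0\}$ and back have rates $6(1-\pi)$ and $2\pi$. The nonzero eigenvalue of a two-state chain is the sum of its rates. Thus
$$
3\gamma_3=\min\{3,\ 2+2\pi,\ 6-4\pi\},
$$
and $\gamma_3=1$ exactly when $\frac12\le\pi\le\frac34$. Now apply Corollary \ref{triangle} and \eqref{upper}.
\end{proof}

The binomial weights, for which the process is a projection of a card shuffle, correspond to the single value $\rho=1/4$. The exact identity persists on a whole interval around this value.

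\subsection{Kac's walks}
Let $\nu$ be uniform on the set of velocities $\omega_1,\dots,\omega_n\in\bbR^3$ with $\sum_x\omega_x=0$ and $\sum_x|\omega_x|^2=n$, where $n\ge3$. Resampling two velocities given the others is a collision that conserves momentum and energy, with a uniform scattering direction.

Carlen, Geronimo and Loss \cite{CGL} proved that the operator $\frac2{n-1}\sum_e(1-T_e)$ has gap $\frac23\frac n{n-1}$. In our notation, $\gap(K_n)=2n/3$. Theorem \ref{main} gives
$$
\tfrac23\,\lambda(G)\le\gap(G)\le\lambda(G)
$$
on every weighted graph, and the constant $2/3$ is optimal for each $n$. For instance, on a box of side $\ell$ in $\mathbb Z^d$ with unit weights, the gap lies between $\frac43(1-\cos\frac\pi\ell)$ and $2(1-\cos\frac\pi\ell)$, in every dimension.

For Kac's original walk on the sphere in $\bbR^n$, one has $\gap(K_n)=(n+2)/2$ by \cite{CCL,M}. Hence $\gap(G)\ge\frac{n+2}{2n}\lambda(G)$. For functions of the energies $\omega_x^2$, this bound is already contained in \cite[Section 1.2]{CQS}.

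\subsection{Tables and groups}
We close with two further families covered by Theorem \ref{main}.

Let $\nu$ be uniform on the nonnegative integer matrices, or the binary matrices, with $n$ rows, equal row sums and prescribed column sums. The rows are exchangeable, so the chain that resamples two rows given the others is a heat bath. It is conservative as soon as there is more than one such matrix, since the entries of each column have a fixed sum.

Next, let a compact group contain a copy of $S_n$, together with closed subgroups indexed by $E$ that are permuted accordingly under conjugation by $S_n$. Suppose that the subgroup indexed by $xy$ contains the transposition of $x$ and $y$. Haar averaging over these subgroups is then a pair system in every unitary representation of the group. Examples are the $2\times2$ coordinate blocks of $O(n)$, $U(n)$ and $GL_n(\mathbb F_q)$, and the two-qudit gates of a random quantum circuit.

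In each of these cases, any mean-field bound $\gap(K_n)\ge\gamma n$ with $\gamma\le1$ implies $\gap(G)\ge\gamma\lambda(G)$ on every weighted graph.

\begin{thebibliography}{99}

\bibitem{AK} G. Alon and G. Kozma, \emph{Comparing with octopi}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).

\bibitem{AKP} G. Alon, G. Kozma and D. Puder, \emph{On the Aldous--Caputo spectral gap conjecture for hypergraphs}, Math. Proc. Cambridge Philos. Soc. (2025); arXiv:2311.02505.

\bibitem{C} P. Caputo, \emph{On the spectral gap of the Kac walk and other binary collision processes}, ALEA Lat. Am. J. Probab. Math. Stat. 4 (2008).

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. 23 (2010), 831--851.

\bibitem{CQS} P. Caputo, M. Quattropani and F. Sau, \emph{Aldous' spectral gap phenomena in stochastic exchange models}, arXiv:2609.10450.

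\bibitem{CCL} E. Carlen, M. C. Carvalho and M. Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003).

\bibitem{CGL} E. Carlen, J. Geronimo and M. Loss, \emph{Determination of the spectral gap in the Kac model for physical momentum and energy-conserving collisions}, SIAM J. Math. Anal. 40 (2008).

\bibitem{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem{HS} J. Hermon and J. Salez, \emph{A version of Aldous' spectral-gap conjecture for the zero range process}, Ann. Appl. Probab. 29 (2019).

\bibitem{KS} S. Kim and F. Sau, \emph{Spectral gap of the symmetric inclusion process}, Ann. Appl. Probab. 34 (2024).

\bibitem{M} D. Maslen, \emph{The eigenvalues of Kac's master equation}, Math. Z. 243 (2003).

\bibitem{QS} M. Quattropani and F. Sau, \emph{Mixing of the averaging process and its discrete dual on finite-dimensional geometries}, Ann. Appl. Probab. 33 (2023).

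\bibitem{S} M. Sasada, \emph{On the spectral gap of the Kac walk and other binary collision processes on $d$-dimensional lattice}, in Symmetries, Integrable Systems and Representations, Springer, 2013.

\end{thebibliography}

\end{document}
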